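# The exact power of detecting an arbitrary covariance spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ke found the detection boundary for many equal weak spikes in a Gaussian covariance matrix when $p/n\to\gamma\ge1$. We determine the optimal asymptotic power uniformly over all positive definite covariance matrices, with known or unknown noise level, assuming only $\min(n,p)\to\infty$. We also determine the optimal power for distinguishing any two configurations of rare and weak spikes. Ke's boundary $\alpha+\beta=1$ turns out to be the first of the boundaries $k\alpha+\beta=1$, $k\ge 1$. Finally, we prove Ke's conjecture on the Gaussian proxy model and find its sharp boundary.

## 1. Introduction

Let $H=\operatorname{diag}(h_1,\dots,h_p)$ with all $h_i>-1$. Let $P_H$ be the law of the $n\times p$ matrix $X$ whose rows, given a Haar matrix $U\in O(p)$, are i.i.d. $N(0,U(I+H)U^\top)$. Put $L_H=dP_H/dP_0$.

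Fix a level $a\in(0,1)$. Write $\pi_a(P,Q)$ for the largest power under $Q$ of a randomized test with level $a$ under $P$. By invariance, $\pi_a(P_0,P_H)$ is also the best power that can be guaranteed against all covariance matrices with the spectrum of $I+H$. Put
$$\Pi_a(d)=\Phi\big(d-\Phi^{-1}(1-a)\big),\qquad \Pi_a(\infty)=1 .$$

### Previous results

* Ke [12, Theorems 1.1 and 1.6] takes $p/n\to\gamma\ge1$ and $r=n^{1-\beta}$ spikes equal to $\delta/(1-\delta)$, where $\delta=n^{-\alpha}$. Detection is impossible if $\alpha+\beta>1$ and possible if $\alpha+\beta<1$. In the critical window the log-likelihood ratio is asymptotically normal.
* Onatski, Moreira and Hallin [17, 18] take $p/n\to\gamma\in(0,\infty)$ and a *fixed* number of spikes in $[0,\sqrt\gamma)$. The optimal power is $\Pi_a(d)$ with $d^2=-\frac12\sum_{i,j}\log(1-h_ih_j/\gamma)$. They also treat unknown noise level. Other ensembles, other priors and tests between two ranks are studied, at fixed rank, in [1, 10, 11].
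* Cai and Ma [2] give a test with asymptotic worst-case power $\Pi_a(b^2/2)$ against $\|\Sigma-I\|_F\ge b\sqrt{p/n}$. Their lower bound matches only in rate and needs bounded $p/n$.
* Hansen, Ploberger and Tong [7] obtain the exact optimal power against a dense alternative with a GOE-distributed direction, for $p/n\to\gamma\in(0,\infty)$.

### New results

Define
$$\theta_i=\sqrt{n/p}\;h_i,\qquad s_k=\sum_i\theta_i^k,\qquad \mu_k(H)=\frac{s_k}{\sqrt{2k}},\qquad d(H)=\|\mu(H)\|_{\ell^2}\in[0,\infty].$$
Throughout, $G$ denotes a standard Gaussian matrix independent of everything else. Define the polynomial statistics
$$T_k(X)=\frac1{\sqrt{2k}}\,E_G\operatorname{tr}\Big[\frac{(X+iG)(X+iG)^\top}{\sqrt{np}}\Big]^k .$$

**Theorem 1.** *Let $n\wedge p\to\infty$, with no restriction on $p/n$.*

*(a) With the supremum over all $H\succ -I$,*
$$\sup_H\big|\pi_a(P_0,P_H)-\Pi_a(d(H))\big|\to0 .$$

*(b) (Unknown noise level.) Let $\pi_a^*(H)$ be the supremum of $\inf_{\tau>0}E_H\psi(\tau X)$ over tests $\psi$ with $\sup_{\tau>0}E_0\psi(\tau X)\le a$. Normalize the scale of $I+H$ so that $\operatorname{tr}H=0$. Then*
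$$\sup_{\operatorname{tr}H=0}\big|\pi^*_a(H)-\Pi_a(d(H))\big|\to0 .$$

*(c) Along any sequence with $d(H)$ bounded, $(T_k-\mu_k)_{k\le K}\Rightarrow N(0,I_K)$ under $P_H$ for each $K$, and*
$$\lim_{K\to\infty}\limsup\; E_0\Big[1\wedge\Big|L_H-\exp\sum_{k\le K}\big(\mu_kT_k-\tfrac12\mu_k^2\big)\Big|\Big]=0 .$$

If $\|\theta\|_\infty<1$, then $d^2=-\frac12\sum_{i,j}\log(1-\theta_i\theta_j)$. Otherwise $d=\infty$. So the fixed-rank formula of [18] holds uniformly over all ranks, spike sizes, signs and aspect ratios.

The next theorem allows both hypotheses to be far from white noise.

**Theorem 2.** *Let $p/n\to\gamma\in(0,\infty)$ and $\alpha>0$. If $H$ and $H'$ have rank $o(n)$ and operator norm $O(n^{-\alpha})$, then*
$$\pi_a(P_H,P_{H'})=\Pi_a\big(\|\mu(H')-\mu(H)\|_{\ell^2}\big)+o(1).$$

Total variation distance equals $\sup_a(\pi_a-a)$, and $\pi_a$ is monotone in $a$. Hence in Theorems 1(a) and 2 this distance is $2\Phi(d/2)-1+o(1)$, where $d$ is the argument of $\Pi_a$.

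**Corollary 3.** *In (i)–(iii), let $p/n\to\gamma\in(0,\infty)$, $r=\lfloor n^{1-\beta}\rfloor$ and $\delta=n^{-\alpha}$, with $\alpha,\beta\in(0,1)$.*

*(i) In Ke's model the optimal power is $\Pi_a(r\delta/\sqrt{2\gamma})+o(1)$. With unknown noise level it is $\Pi_a(r\delta^2/(2\gamma))+o(1)$, so the boundary moves to $2\alpha+\beta=1$.*

*(ii) Consider spikes $(\delta u_i)_{i\le r}$ and $(\delta v_i)_{i\le r}$ with $u_i,v_i$ uniformly bounded. Suppose their first $k-1$ power sums agree and $r^{-1}\sum_i(v_i^k-u_i^k)\to c\neq0$. The optimal power for distinguishing them is $\Pi_a\big(|c|r\delta^k/\sqrt{2k\gamma^k}\big)+o(1)$. The boundary is $k\alpha+\beta=1$.*

*(iii) Ke's proxy model has covariance $(I-\delta YY^\top/p)^{-1}$, where $Y$ is a standard Gaussian $p\times r$ matrix, set to zero on an event of vanishing probability on which $\|Y\|$ is large. Its total variation distance from Ke's model tends to $0$ if $\alpha+\beta>1/2$, and to $1$ if $\alpha+\beta<1/2$.*

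*(iv) For fixed $b>0$ and $n\wedge p\to\infty$, the minimax power for testing $\Sigma=I$ against $\|\Sigma-I\|_F\ge b\sqrt{p/n}$ tends to $\Pi_a(b^2/2)$.*

Ke [12, §4.8] conjectured the convergence to $0$ in (iii) in the smaller region $\alpha>\max\{1-5\beta/4,(1-\beta)/2\}$. For proportional $p$ and $n$, the lower bound in (iv) is essentially contained in [7]. Here it also covers $p/n\to0$ and $p/n\to\infty$.

**Method.** The second moment of $L_H$ can be infinite even when $d(H)$ is small. We therefore prove only contiguity, and then upgrade it to an exact expansion by comparison with a slightly larger sample. Theorem 2 uses a Lindeberg-type replacement argument with signed measures.

The $T_k$ are analogues of the signed cycles of [1]. Conditioning the spike in a second moment computation is as in [19], and comparison by adding noise is as in [12]. A related passage from low-degree information to spectral indistinguishability, in the Wigner setting, appears in [3].

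## 2. Zonal calculus

### 2.1 Classical identities

Put $t_k(A)=\operatorname{tr}A^k/\sqrt{2k}$, identifying vectors with diagonal matrices, so that $\mu_k=t_k(\theta)$. Symmetric functions are polynomials in $t_1,t_2,\dots$, with $\deg t_k=k$. Give them the inner product in which the monomials $t^{\mathbf m}=\prod_k t_k^{m_k}$ are orthogonal, with squared norms $\mathbf m!=\prod_k m_k!$.

The normalized zonal polynomials $Z_\kappa$, indexed by partitions, form an orthonormal basis, and $Z_\kappa$ is homogeneous of degree $|\kappa|$. In $m$ variables, those with length $\ell(\kappa)>m$ vanish and the others are linearly independent. Put
$$c_{ij}=2j-i-1,\qquad [m]_\kappa=\prod_{(i,j)\in\kappa}\Big(1+\frac{c_{ij}}m\Big),\qquad (m/2)_\kappa=(m/2)^{|\kappa|}[m]_\kappa .$$

For complex symmetric $m\times m$ matrices $A,B$, the following hold as power series identities [9; 15, VI.10 and VII.2]:
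$$\sum_\kappa Z_\kappa(x)Z_\kappa(y)=\exp\sum_kt_k(x)t_k(y)=\prod_{i,j}(1-x_iy_j)^{-1/2},\tag{1}$$
$$\int_{O(m)}e^{\operatorname{tr}AOBO^\top}dO=\sum_{\ell(\kappa)\le m}\frac{Z_\kappa(A)Z_\kappa(B)}{(m/2)_\kappa},\tag{2}$$
$$\int_{O(m)}\det(I-AOBO^\top)^{-u/2}dO=\sum_{\ell(\kappa)\le m}\frac{(u/2)_\kappa}{(m/2)_\kappa}Z_\kappa(A)Z_\kappa(B).\tag{3}$$

Let $w_\kappa=(n/2)_\kappa/(p/2)_\kappa$. For $\ell(\kappa)\le n\wedge p$,
$$[n]_\kappa,\ [p]_\kappa\ge e^{-|\kappa|},\qquad w_\kappa\le\big(e\max(1,n/p)\big)^{|\kappa|}.\tag{4}$$
Indeed, $1+c_{ij}/m\ge(m-i+1)/m$ and $\frac{n+c_{ij}}{p+c_{ij}}\le\max(1,\frac np)\frac p{p-i+1}$. In a column of length $l\le m$, use $\prod_{i\le l}(m-i+1)=l!\binom ml\ge(m/e)^l$.

For a formal series $f=\sum f_\kappa Z_\kappa$, put $\|f\|_R^2=\sum R^{|\kappa|}f_\kappa^2$. Then
$$\Big\|\exp\sum_k c_kt_k\Big\|_R^2=\exp\sum_kR^kc_k^2,\qquad \|fg\|_R\le\|f\|_{2R}\|g\|_{2R}.\tag{5}$$
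Both follow by expanding in the monomials $t^{\mathbf m}$. For the second, use Cauchy–Schwarz and $\sum_{\mathbf a+\mathbf b=\mathbf m}\mathbf m!/(\mathbf a!\,\mathbf b!)\le2^{\deg t^{\mathbf m}}$.

### 2.2 A Plancherel formula

For a polynomial $f$ on $\mathbb R^{n\times p}$, let $f^\circ(X)=E_Gf(X+iG)$. This is Wick ordering. It maps homogeneous polynomials of degree $j$ bijectively onto the $j$th Wiener chaos, preserves leading terms, and commutes with rotations. Call a function *invariant* if it is unchanged by left and right orthogonal multiplication. Put
$$\phi_\kappa=\frac{Z_\kappa(XX^\top)^\circ}{2^{|\kappa|}\sqrt{(n/2)_\kappa(p/2)_\kappa}},\qquad \ell(\kappa)\le n\wedge p .$$

Let $\lambda$ be a signed measure on $\mathbb R^{n\times p}$ that has all moments and is invariant under $O(n)$ on the left. Define its *transform*, a formal power series in a symmetric $n\times n$ matrix $S$, by
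$$F_\lambda(S)=\int E_G\exp\Big(\tfrac12\operatorname{tr}S(X+iG)(X+iG)^\top\Big)\,d\lambda(X).$$
Three properties follow from the definition and the Gaussian moment formula.

* Transforms multiply when independent blocks of columns are concatenated.
* A column with law $N_h:=N(0,(1+h)I_n)$ has transform $D_h(S):=\det(I-hS)^{-1/2}$.
* The law of $M$ plus independent standard Gaussian noise has transform $E\exp(\frac12\operatorname{tr}SMM^\top)$.

**Lemma 4.** *The $\phi_\kappa$ form an orthonormal basis of the invariant functions in $L^2(P_0)$. Moreover $F_\lambda=\sum_{\ell(\kappa)\le n\wedge p}F_\kappa Z_\kappa$, where $\int\phi_\kappa\,d\lambda=\sqrt{w_\kappa}F_\kappa$. In particular,*
$$E_H\phi_\kappa=\sqrt{w_\kappa}\,Z_\kappa(H).\tag{6}$$
*If $\lambda$ has a density in $L^2(P_0)$, and $\bar\lambda$ is its average over right rotations, then*
$$\|d\bar\lambda/dP_0\|_{L^2}^2=\sum w_\kappa F_\kappa^2.\tag{7}$$

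*Proof.* Replace $S$ by $OSO^\top$, average over $O$, and apply (2). This gives the formula for $F_\kappa$. Then (1) gives (6).

The $Z_\kappa(XX^\top)$ with $\ell(\kappa)\le n\wedge p$ form a basis of the invariant polynomials. So the $\phi_\kappa$ with $|\kappa|=k$ form a basis of the invariant part of chaos $2k$, and odd chaoses have no invariant part. Let $\mathcal G_k$ be their Gram matrix, and let $v_k(H)=(E_H\phi_\kappa)_{|\kappa|=k}$. For small $H,H'$, Parseval's identity, a Gaussian integral and (3) give
$$\sum_kv_k(H)^\top\mathcal G_k^{-1}v_k(H')=E_0L_HL_{H'}=\int_{O(p)}\det(I-HOH'O^\top)^{-n/2}dO=\sum_kv_k(H)^\top v_k(H').$$
Compare homogeneous parts. Linear independence of the $Z_\kappa$ forces $\mathcal G_k=I$. Formula (7) is now Parseval's identity. ∎

Up to normalization, the $\phi_\kappa$ are Constantine's Laguerre polynomials [4].

### 2.3 A central limit theorem

For a symmetric function $f$, put $\hat f=f(XX^\top/\sqrt{np})^\circ$. Then $T_k=\hat t_k$, and
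$$\hat Z_\kappa=\sqrt{[n]_\kappa[p]_\kappa}\,\phi_\kappa,\qquad E_H\hat Z_\kappa=[n]_\kappa Z_\kappa(\theta).\tag{8}$$
Hence $E_0\hat f\hat g\to\langle f,g\rangle$ for fixed $f,g$ as $n\wedge p\to\infty$.

Fix $K$ and write $T=(T_1,\dots,T_K)$. Let $\mathrm{He}_{\mathbf m}$ denote a product of monic Hermite polynomials.

**Lemma 5.** *As $n\wedge p\to\infty$, $\widehat{t^{\mathbf m}}-\mathrm{He}_{\mathbf m}(T)\to0$ in $L^2(P_0)$. If $s_1,s_2$ are bounded, then $T-(\mu_k)_{k\le K}\Rightarrow N(0,I_K)$ under $P_H$.*

*Proof.* We use the fourth moment theorem of Nualart–Peccati and Peccati–Tudor [16, Theorems 5.2.7 and 6.2.3]. It says that a vector of multiple Wiener integrals $I_q(f)$ of fixed orders, with covariance tending to $I$, converges to $N(0,I)$ if the contractions $f\otimes_jf$, $0<j<q$, of each component tend to zero. We also use the identity [16, §5.2]
$$\|I_{2q}(f\otimes f)\|^2=2\|I_q(f)\|^4+q!^2\sum_{0<j<q}\binom qj^2\|f\otimes_jf\|^2 .$$

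Write $T_k=I_{2k}(f)$. The top chaos component of $T_k^2$ is $I_{4k}(f\otimes f)=\widehat{t_k^2}$. Its squared norm tends to $2$, while $\|T_k\|^2\to1$. So the contractions vanish in the limit, and $T\Rightarrow N(0,I_K)$ under $P_0$. All moments converge by hypercontractivity.

The top chaos component of $\mathrm{He}_{\mathbf m}(T)$ is $\widehat{t^{\mathbf m}}$. Both have squared norm tending to $\mathbf m!$. Pythagoras' theorem gives the first claim.

If $s_1,s_2$ are bounded, so is each $s_k$. By (8), $|E_Hq|=O(\|q\|_{L^2(P_0)})$ for invariant polynomials $q$ of bounded degree. Therefore
$$E_H\mathrm{He}_{\mathbf m}(T)=E_H\widehat{t^{\mathbf m}}+o(1)=\mu^{\mathbf m}+o(1).$$
These are the Hermite moments of $N(\mu,I_K)$, and the method of moments finishes the proof. ∎

## 3. Contiguity

We have $|s_k|\le s_2\|\theta\|_\infty^{k-2}$ for $k\ge2$, and $d^2\ge\sum_k\|\theta\|_\infty^{4k}/(4k)$. Thus $\limsup d(H)<\infty$ if and only if
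$$s_1=O(1),\qquad s_2=O(1),\qquad\limsup\|\theta\|_\infty<1.\tag{B}$$
Under (B), the tails $\sum_{k>K}\mu_k^2$ are uniformly small. Write $Q\triangleleft P$ if $Q$ is contiguous to $P$.

**Proposition 6.** *If $n\wedge p\to\infty$ and (B) holds, then $P_H\triangleleft P_0$.*

*Proof.* It suffices to argue along subsequences. So assume that either $p/n\le\Gamma$ for some $\Gamma\ge1$, or $p/n\to\infty$. Assume also $\|\theta\|_\infty\le\rho<1$.

**Step 1: one spike.** Let $H=\operatorname{diag}(h,0,\dots,0)$, and let $u$ be uniform on the unit sphere of $\mathbb R^p$. If $-1<h<0$, Bernoulli's inequality $1-h^2x\ge(1-x)^{h^2}$ gives
$$E_0L_H^2=E(1-h^2u_1^2)^{-n/2}\le E(1-u_1^2)^{-p\rho^2/2}=\frac{B(\frac12,\frac{p-1-p\rho^2}2)}{B(\frac12,\frac{p-1}2)}\to(1-\rho^2)^{-1/2}.$$

If $h\ge0$, write $X=G+\sqrt h\,gu^\top$ with $g\sim N(0,I_n)$. Fix $\varepsilon>0$ with $\rho_1=(1+\varepsilon)\rho<1$. Condition on $|g|^2\le(1+\varepsilon)n$, an event whose probability tends to one. With tildes denoting independent copies and $v$ uniform on the unit sphere of $\mathbb R^n$, the conditioned likelihood ratio has second moment
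$$Ee^{h\langle g,\tilde g\rangle\langle u,\tilde u\rangle}\le Ee^{h^2\langle g,\tilde g\rangle^2/(2p)}\le Ee^{\rho_1^2nv_1^2/2}\le(1-\rho_1^2)^{-1/2}.$$
Here we used that the even moments of $\sqrt p\,u_1$ and $\sqrt n\,v_1$ are at most the Gaussian ones. Contiguity follows in both cases.

**Step 2: removing the large spikes.** The matrix $XX^\top$ is sufficient. Its law $Q(h_1,\dots,h_p)$ is that of $\sum_i(1+h_i)g_ig_i^\top$, with $g_i$ i.i.d. $N(0,I_n)$. Convolution with a common probability measure preserves contiguity. So if $Q(h_2,\dots,h_p)\triangleleft Q(0,\dots,0)$ in dimension $p-1$, then Step 1 gives
$$Q(h_1,h_2,\dots,h_p)\triangleleft Q(h_1,0,\dots,0)\triangleleft Q(0,0,\dots,0).$$

For fixed $\eta>0$, only boundedly many $|\theta_i|$ exceed $\eta/2$. Deleting them multiplies the remaining $\theta_i$ by $1+o(1)$ and preserves (B). We may therefore assume $\|\theta\|_\infty\le\eta$, for any fixed $\eta>0$ we choose.

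**Step 3: $p/n\le\Gamma$.** Take $\eta=1/(2\sqrt{e\Gamma})$. Then $\|H\|<1$, so $L_H\in L^2(P_0)$. By (6), (4) and (1),
$$E_0L_H^2\le\sum_\kappa(e\Gamma)^{|\kappa|}Z_\kappa(\theta)^2=\exp\sum_k(e\Gamma)^k\mu_k^2=O(1).$$

**Step 4: $p/n\to\infty$.** Take $\eta=1/200$.

*An integral formula.* Let $\mathcal D$ be the set of complex symmetric $n\times n$ matrices with $\|S\|<1$. Put
$$V(S)=-\log\det(I-S\bar S),\qquad b=p/2-n-1\ge p/4 .$$
Let $\nu$ be the probability measure on $\mathcal D$ with density proportional to $e^{-bV}$. Hua's reproducing formula [8; 5, §3], valid for $p>2n$, says that
$$f(S')=\int\det(I-S'\bar S)^{-p/2}f(S)\,d\nu(S)$$
for holomorphic polynomials $f$. Take $f=Z_\kappa$, average over $S\mapsto OSO^\top$, and use (3) with $m=n$ and $u=p$. This shows that the $Z_\kappa$, $\ell(\kappa)\le n$, are orthogonal in $L^2(\nu)$ with squared norms $w_\kappa$. Hence, for $F=\sum F_\kappa Z_\kappa$ with real coefficients and holomorphic near $\overline{\mathcal D}$,
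$$\sum w_\kappa F_\kappa^2=\int|F|^2d\nu.\tag{9}$$

*Conditioning.* Before the Haar rotation, represent each column with $h_i>0$ as standard Gaussian noise plus $\sqrt{h_i}\,g_i$. Put
$$A=\frac1n\sum_{h_i>0}\theta_i(g_ig_i^\top-I_n).$$
Then $E(\operatorname{tr}A)^2\le2s_2/n$ and $E\operatorname{tr}A^2\le2s_2$. For a unit vector $v$, the weighted chi-square bound [13, Lemma 1] gives
$$P\big(n|v^\top Av|>2\sqrt{s_2x}+2\eta x\big)\le2e^{-x}.$$
Take $x=3n$ and a $\frac14$-net of size at most $9^n$. This gives $\|A\|\le13\eta$ with probability tending to one. So for fixed $\varepsilon>0$ the event
$$\mathcal E=\{|\operatorname{tr}A|\le1,\ \operatorname{tr}A^2\le2s_2/\varepsilon,\ \|A\|\le13\eta\}$$
has probability at least $1-\varepsilon-o(1)$.

Since $\varepsilon$ is arbitrary, it suffices to bound the second moment of the likelihood ratio of the model conditioned on $\mathcal E$. That ratio lies in $L^2(P_0)$, because the conditioned model is a mixture of Gaussians with bounded means and variances in $(0,1]$. Let $H_-=\operatorname{diag}(h_i\wedge0)$. The transform of the conditioned model is $F_1F_2$, where
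$$F_1(S)=E\big[e^{\frac12\sqrt{np}\operatorname{tr}SA}\,\big|\,\mathcal E\big],\qquad F_2(S)=\exp\Big(\tfrac12\operatorname{tr}H\operatorname{tr}S+\sum_{k\ge2}\frac{\operatorname{tr}H_-^k\operatorname{tr}S^k}{2k}\Big).$$
Both factors are holomorphic near $\overline{\mathcal D}$. By (7), (9) and Cauchy–Schwarz, it suffices to bound $\int|F_1|^4d\nu$ and $\int|F_2|^4d\nu$.

*The factor $F_1$.* Let $A'$ be the sum of two independent copies of $A$ conditioned on $\mathcal E$. Then $F_1^2=E\exp(\frac12\sqrt{np}\operatorname{tr}SA')$. By (2), (9), (4) and (1),
$$\int|F_1|^4d\nu=\sum_{\ell(\kappa)\le n}\frac{(EZ_\kappa(A'))^2}{[n]_\kappa[p]_\kappa}\le E\exp\sum_kt_k(eA')^2 .$$
This is bounded, because $\|eA'\|\le\frac12$ and $\operatorname{tr}A'$ and $\operatorname{tr}A'^2$ are bounded.

*The factor $F_2$.* We have $|F_2|^4=e^{2u_1+2u_2}$, where
$$u_1=\operatorname{tr}H\,\operatorname{Re}\operatorname{tr}S,\qquad u_2=\sum_{k\ge2}\frac{\operatorname{tr}H_-^k\,\operatorname{Re}\operatorname{tr}S^k}k .$$
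It suffices to bound $\int e^{4u_1}d\nu$ and $\int e^{4u_2}d\nu$.

In terms of Schatten norms, $V=\sum_{k\ge1}\|S\|_{2k}^{2k}/k$, so $V-\|S\|_F^2$ is convex. By the Bakry–Émery criterion and Herbst's argument [14, Chapter 5], every mean-zero $\Lambda$-Lipschitz function $u$ satisfies
$$Ee^u\le e^{\Lambda^2/(4b)}.\tag{10}$$
This holds under $\nu$, and under $\nu$ conditioned on a convex set. The function $u_1$ has mean zero and is $|s_1|\sqrt p$-Lipschitz, so $\int e^{4u_1}d\nu=O(1)$.

For a constant $x$, let $\mathcal C=\{\|S\|\le x\sqrt{n/p}\}$. Eventually $x\sqrt{n/p}\le\frac12$. Since $|\operatorname{tr}H_-^k|\le\operatorname{tr}H^2=s_2p/n$, the function $u_2$ is $2s_2x\sqrt p$-Lipschitz on $\mathcal C$. It has mean zero on $\mathcal C$, by the symmetry $S\mapsto e^{i\varphi}S$. So (10) gives $\int_{\mathcal C}e^{4u_2}d\nu=O(1)$.

Apply (10) to multiples of the linear forms $\operatorname{Re}y^\top Sz$, with $y,z$ in a $\frac14$-net of the complex unit sphere. This gives
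$$\nu(\mathcal C^c)\le9^{4n}e^{-x^2n/16}.$$
Next, $\sum_{k\ge2}t^k/k\le-\log(1-t^2)$ on $[0,1)$. Applied to the singular values of $S$, this gives $|u_2|\le(s_2p/n)V$.

For $0\le\lambda<b$, put $\sigma^2=1-\lambda/b$. The inequality $V(\sigma S)\le\sigma^2V(S)$ and a change of variables give
$$\int e^{\lambda V}d\nu\le(1-\lambda/b)^{-n(n+1)/2}.$$
With $\lambda=8s_2p/n$, we get $\int e^{8u_2}d\nu\le e^{Cn}$, where $C$ does not depend on $x$. For large fixed $x$, Cauchy–Schwarz gives $\int_{\mathcal C^c}e^{4u_2}d\nu\le1$. ∎

## 4. Proof of Theorem 1

### Part (c)

The central limit theorem is Lemma 5. For the expansion, choose $\zeta>0$ so that (B) still holds for the same $H$ with sample size $n'=\lceil(1+\zeta)n\rceil$. Let $L'$ and $\phi_\kappa'$ be the likelihood ratio and the basis for that sample size. Let $\mathcal F$ be generated by the first $n$ rows. Then
$$E_0[L'\mid\mathcal F]=L_H,\qquad E_0[\phi'_\kappa\mid\mathcal F]=\Big(\prod_{(i,j)\in\kappa}\frac{n+c_{ij}}{n'+c_{ij}}\Big)^{1/2}\phi_\kappa ,$$
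where the last expression is read as zero if $\ell(\kappa)>n$. The second identity holds because integrating out variables of $f^\circ$ amounts to setting them to zero in $f$.

For $\ell(\kappa)\le n$, each factor in the product lies in $(0,1]$. If $|\kappa|>K$, at least $K$ cells have $c_{ij}\le2K$. So the product is at most $(1+\zeta)^{-K}+o(1)$, uniformly over $|\kappa|>K$.

Fix $\varepsilon>0$. By Proposition 6, there is a constant $M$ with $\limsup E_0(L'-M)_+\le\varepsilon$. Choose $K$ with $M(1+\zeta)^{-K/2}\le\varepsilon$. Expand $L'\wedge M$ in the $\phi'_\kappa$, keep the terms with $|\kappa|\le K$, and condition on $\mathcal F$. We obtain an invariant polynomial $q_n$ of degree at most $2K$ with
$$\|q_n\|_{L^2}\le M,\qquad\limsup E_0|L_H-q_n|\le2\varepsilon .$$

By Lemma 5, every subsequence has a further subsequence along which each $\mu_k$ converges and $q_n=q(T_1,\dots,T_K)+o_{L^2}(1)$ for a fixed polynomial $q$. Let $K'\ge K$ and $\xi\sim N(0,I_{K'})$. Put $\Lambda(\xi)=\exp\sum_{k\le K'}(\mu_k\xi_k-\mu_k^2/2)$, using the limiting $\mu_k$. For continuous $g$ with $|g|\le1$, Lemma 5 gives
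$$E_0\big[(L_H-q_n)\,g(T_1,\dots,T_{K'})\big]\to E\big[(\Lambda-q)(\xi)\,g(\xi)\big].$$
Hence $E|\Lambda(\xi)-q(\xi)|\le2\varepsilon$. By the triangle inequality,
$$\limsup E_0\big[1\wedge|L_H-\Lambda(T_1,\dots,T_{K'})|\big]\le4\varepsilon .$$
Since $K$ does not depend on the subsequence, (c) follows.

### Part (a)

It suffices to consider sequences with $d(H)\to d\in[0,\infty]$. If $d<\infty$, part (c) gives $L_H\Rightarrow e^{d\xi-d^2/2}$ under $P_0$, with $\xi\sim N(0,1)$. By the Neyman–Pearson lemma,
$$\pi_a(P_0,P_H)=\min_{0\le c\le1/a}\{ca+1-E_0(L_H\wedge c)\}\to\Pi_a(d).$$

Suppose $d=\infty$, and fix $M$. The function $t\mapsto d(tH)$ increases continuously from $0$ to $\infty$ on $[0,1/\|\theta\|_\infty)$. So eventually there is $t<1$ with $d(tH)=M$. The map $X\mapsto\sqrt t\,X+\sqrt{1-t}\,G$ preserves $P_0$ and sends $P_H$ to $P_{tH}$. Thus $\liminf\pi_a(P_0,P_H)\ge\Pi_a(M)$. Let $M\to\infty$.

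### Part (b)

Since $\pi_a^*(H)\le\pi_a(P_0,P_H)$, we need only construct scale-invariant tests.

*Case $d(H)\to d<\infty$.* We may assume $d>0$, since otherwise the constant test suffices. Fix $u\in\mathbb R$. Put $\tau=\exp(u\sqrt{2/(np)})$ and $I+H_\tau=\tau(I+H)$. Then $H_\tau$ and $(\tau-1)I$ satisfy (B), and
$$\mu(H_\tau)=\mu(H)+(u,0,0,\dots)+o(1),\qquad \mu((\tau-1)I)\to(u,0,0,\dots).$$
Since $\mu_1(H)=0$, part (c) gives
$$L_H(X/\sqrt\tau)=\frac{L_{H_\tau}(X)}{L_{(\tau-1)I}(X)}=L_H(X)+o_{P_0}(1).\tag{11}$$
By dominated convergence, (11) also holds for an independent $u\sim N(0,1)$.

Put $Y=\sqrt{np/2}\,\log(\|X\|_F^2/(np))$. Under $P_0$, $Y$ is independent of $X/\|X\|_F$. It converges in total variation to $N(0,1)$, by Stirling's formula and Scheffé's lemma. The rescaling in (11) replaces $Y$ by $Y-u$.

Let $X^*$ be obtained from $X$ by replacing $Y$ with an independent draw $Y^*$ from its null law. The pairs $(Y,Y^*)$ and $(Y,Y-u)$ converge in total variation to nondegenerate Gaussian laws, so they are mutually contiguous. Hence $L_H(X^*)-L_H(X)\to0$ in probability under $P_0$, and also under $P_H$ by Proposition 6. The Neyman–Pearson test applied to $X^*$ is scale invariant, has level $a$, and has limiting power $\Pi_a(d)$.

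*Case $d(H)\to\infty$ and $\operatorname{tr}H^2/p\to0$.* Let $d_m$ be the value of $d(H)$ for sample size $m$. Fix $M$, and take the largest $m$ with $d_m\le M$. Then $m<n$, and $m\to\infty$ because $\operatorname{tr}H=0$ and $\operatorname{tr}H^2/p\to0$. By (B), $d_{m+1}-d_m\to0$, so $d_m\to M$. Apply the previous case to the first $m$ rows, and let $M\to\infty$.

*Case $\operatorname{tr}H^2/p\ge c>0$.* Let $\Sigma=I+H$, and let $X_j$ be the rows of $X$. Consider the scale-invariant statistic
$$R=\frac{p\cdot\operatorname{avg}_{j\le n/2}\langle X_{2j-1},X_{2j}\rangle^2}{(\operatorname{avg}_{j\le n}|X_j|^2)^2}.$$
We have $E\langle X_1,X_2\rangle^2=\operatorname{tr}\Sigma^2$ and $E\langle X_1,X_2\rangle^4\le9(\operatorname{tr}\Sigma^2)^2$. Also $E|X_1|^2=p$ and $\operatorname{Var}|X_1|^2\le2p^2$. By Chebyshev's inequality, $R/(1+\operatorname{tr}H^2/p)\to1$ under $P_H$, while $R\to1$ under $P_0$. So rejecting when $R>1+c/2$ is consistent.

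Every sequence has a subsequence in one of these three cases. ∎

## 5. Proof of Theorem 2

Let $\Delta=\mu(H')-\mu(H)$, and fix an integer $K>1/\alpha$. Then $\sum_{k>K}\Delta_k^2\to0$. Passing to a subsequence, assume $\|\Delta\|\to d\in[0,\infty]$.

### Attaining the power

Let $Y_k=t_k(XX^\top/\sqrt{np})$ for $k\le K$, and let $\Sigma=I+H$. By Wick's formula, $E\operatorname{tr}(G\Sigma G^\top)^k$ is a sum over pairings of terms $n^{u}\prod_{j=1}^v\operatorname{tr}\Sigma^{k_j}$ with $\sum_j k_j=k$. Here $u+v\le k+1$, because $u+v$ counts the vertices of a connected graph with $k$ edges. Writing $\mu=(\mu_1,\dots,\mu_K)$, it follows that
$$E_HY=E_0Y+B\mu+N(\mu).\tag{12}$$
The matrix $B$ is bounded and lower triangular. The polynomial map $N$ has only monomials of degrees $v\ge2$, with coefficients $O(n^{1-v})$. Neither depends on $H$.

Write $Y_k-E_0Y_k=\hat f_k$, where $f_k$ is $t_k$ plus terms of lower degree. By (8), the map sending $f$ to the symmetric function $\theta\mapsto E_H\hat f$ tends to the identity in each fixed degree. So (12) gives $f_k=\sum_jB_{kj}t_j+o(1)$ coefficientwise. In particular $B_{kk}\to1$, and
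$$\tilde T:=B^{-1}(Y-E_0Y)=T+o_{L^2(P_0)}(1).$$

The gradient of $G\mapsto Y_k(G\Sigma^{1/2})-Y_k(G)$ is
$$\sqrt{2k}\,(np)^{-k/2}\big[(G\Sigma G^\top)^{k-1}G\Sigma-(GG^\top)^{k-1}G\big].$$
Its operator norm is at most $Cn^{-k}\|G\|^{2k-1}\|H\|$. By the Gaussian Poincaré inequality, this function of $G$ has variance $O(\|H\|^2)=o(1)$.

Therefore $\tilde T-E_H\tilde T\Rightarrow N(0,I_K)$ under $P_H$, and likewise under $P_{H'}$. Since $\mu(H)/n$ and $\mu(H')/n$ tend to zero, (12) gives
$$E_{H'}\tilde T-E_H\tilde T=(\Delta_k)_{k\le K}+o(\|\Delta\|).$$
Thresholding $\sum_{k\le K}\Delta_k\tilde T_k$ thus attains power $\Pi_a(d)+o(1)$. If $d=0$, use the constant test.

### No test does better

Assume $d<\infty$ and that each $\Delta_k$ converges. Permute the entries so that $H$ and $H'$ are supported on the first $r=o(n)$ coordinates, and put $q=p-r$. We move the difference between the two models into a signed density on the $q$ white columns.

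Steinitz's lemma [6] states that vectors in the unit ball of $\mathbb R^K$ with sum zero can be ordered so that all partial sums have norm at most $K$. The vectors $(h_i'^k-h_i^k)_{k\le K}$, $i\le r$, are bounded and have a bounded sum. Applying the lemma after subtracting their mean, we can order the pairs $(h_i,h_i')$ so that all partial sums are bounded.

Regard $D_h=\exp\sum_kh^kt_k/\sqrt{2k}$ as a formal series, and put
$$\Psi_j=\prod_{j<i\le r}\frac{D_{h_i'}}{D_{h_i}}=\exp\sum_kb_{jk}t_k,\qquad b_{jk}=\sum_{j<i\le r}\frac{h_i'^k-h_i^k}{\sqrt{2k}}.$$
The $b_{jk}$ with $k\le K$ are bounded, and $|b_{jk}|\le n(Cn^{-\alpha})^k$ for all $k$. By (5),
$$\max_j\|\Psi_j\|_R=O(1)\quad\text{for every fixed }R.\tag{13}$$

Let $f_j$ be the part of $\Psi_j$ of degree at most $m=\lfloor\sqrt n\rfloor$. Let $P_0^q$ be the standard Gaussian law on $\mathbb R^{n\times q}$. Since $m\le n\wedge q$, Lemma 4 gives an invariant polynomial $u_j$ such that the signed measure $u_jP_0^q$ has transform $f_j$. Note that $u_r=1$.

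Let $\lambda_j$ be the image under $X\mapsto XX^\top$ of
$$u_jP_0^q\otimes N_{h_1'}\otimes\dots\otimes N_{h_j'}\otimes N_{h_{j+1}}\otimes\dots\otimes N_{h_r}.$$
Then $\lambda_r$ is the law of $XX^\top$ under $P_{H'}$. The difference $\lambda_{j-1}-\lambda_j$ is a probability measure convolved with the image of
$$u_{j-1}P_0^q\otimes N_{h_j}-u_jP_0^q\otimes N_{h_j'} .$$

This signed measure on $\mathbb R^{n\times(q+1)}$ has a square-integrable density and transform $f_{j-1}D_{h_j}-f_jD_{h'_j}$. Since $\Psi_{j-1}D_{h_j}=\Psi_jD_{h_j'}$, the transform has no terms of degree at most $m$. Averaging over right rotations does not change the image measure. So (7), (4), (5) and (13) give, for a fixed $R$,
$$\|\lambda_{j-1}-\lambda_j\|_{TV}\le\|f_{j-1}D_{h_j}-f_jD_{h'_j}\|_R\le2^{-m/2}\|f_{j-1}D_{h_j}-f_jD_{h'_j}\|_{2R}\le C2^{-m/2}.$$
Summing over $j$ gives $\|\lambda_0-\lambda_r\|_{TV}\to0$.

Next we find the limit law of $u_0$ under $P_0^q$. By (4) and (13), its components with $|\kappa|>l$ have total $L^2$ norm $O(2^{-l/2})$. Also $(n/q)^{k/2}b_{0k}=\Delta_k+o(1)$ for each $k$. Apply (8) and Lemma 5 in dimension $n\times q$. For fixed $l$, the components with $|\kappa|\le l$ sum to
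$$\sum_{\deg t^{\mathbf m}\le l}\frac{\Delta^{\mathbf m}}{\mathbf m!}\mathrm{He}_{\mathbf m}(T)+o_{L^2}(1).$$
This is the truncated Hermite series of a Gaussian likelihood ratio. Hence $u_0$ is bounded in $L^2$, and $u_0\Rightarrow e^{d\xi-d^2/2}$ with $\xi\sim N(0,1)$.

Finally, let $\psi$ have level $a$ under $P_H$. By sufficiency, take $\psi$ to be a function of $XX^\top$. For $X_0\in\mathbb R^{n\times q}$, put
$$\bar\psi(X_0)=E\,\psi\Big(X_0X_0^\top+\sum_{i\le r}(1+h_i)g_ig_i^\top\Big)\in[0,1].$$
Then $\int\bar\psi\,dP_0^q=E_H\psi\le a$. For every $c\ge0$,
$$E_{H'}\psi=\int u_0\bar\psi\,dP_0^q+o(1)\le ca+\int(u_0-c)_+\,dP_0^q+o(1).$$
The right side tends to $ca+E(e^{d\xi-d^2/2}-c)_+$, whose minimum over $c$ is $\Pi_a(d)$. ∎

## 6. Proof of Corollary 3

We use that $\Pi_a((1+o(1))d)=\Pi_a(d)+o(1)$, uniformly in $d$.

**(i)** In Ke's model, $d\sim\mu_1\sim r\delta/\sqrt{2\gamma}$. After rescaling the covariance to have trace $p$, we have $\mu_1=0$ and $\|\theta\|_\infty\to0$, so $d\sim\mu_2\sim r\delta^2/(2\gamma)$. Apply Theorem 1(a) and (b).

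**(ii)** We have $\Delta_j=0$ for $j<k$, and $\Delta_k\sim cr\delta^k/\sqrt{2k\gamma^k}$. The remaining coordinates have norm $O(r\delta^{k+1})$. Apply Theorem 2.

**(iii)** Let $\eta_1,\dots,\eta_r$ be the eigenvalues of $Y^\top Y/p$. Given these, and outside an event of vanishing probability, the proxy law is $P_{\tilde H}$ with spikes $\delta\eta_i/(1-\delta\eta_i)$. Since $r\to\infty$ and $r/p\to0$, standard Wishart estimates give
$$\max_i|\eta_i-1|=o_P(1),\qquad\sum_i(\eta_i-1)=O_P(\sqrt{r/p}),\qquad\sum_i(\eta_i-1)^2=(1+o_P(1))\frac{r^2}p .$$

Let $H$ be the spike matrix of Ke's model. Taylor expansion at $\eta_i=1$ gives, for each fixed $k$,
$$\operatorname{tr}\tilde H^k-\operatorname{tr}H^k=O_P\big(\delta\sqrt{r/p}+\delta^2r^2/p\big).$$
If $\alpha+\beta>1/2$, this tends to zero. The coordinates $k>1/\alpha$ are jointly negligible, so $\|\mu(\tilde H)-\mu(H)\|\to0$ in probability. Theorem 2 applies to every admissible sequence, so the total variation distance between $P_{\tilde H}$ and $P_H$ tends to zero in probability. Convexity of total variation gives the first claim.

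If $\alpha+\beta<1/2$, then
$$\operatorname{tr}\tilde H-\operatorname{tr}H=\frac{\delta}{(1-\delta)^2}\sum_i(\eta_i-1)+\frac{\delta^2}{(1-\delta)^2}\sum_i\frac{(\eta_i-1)^2}{1-\delta\eta_i}\to+\infty$$
in probability. Given the covariance $\Sigma$, the statistic $\|X\|_F^2/n$ has mean $\operatorname{tr}\Sigma$ and variance $2\operatorname{tr}\Sigma^2/n=O_P(1)$. It therefore separates the two models.

**(iv)** The power $\Pi_a(b^2/2)$ is attained by [2, Theorem 2]. For the converse, take $\lfloor p/2\rfloor$ entries of $\theta$ equal to each of $\pm b/\sqrt{2\lfloor p/2\rfloor}$, and any remaining entry equal to zero. Then $\|H\|\to0$, $\|H\|_F=b\sqrt{p/n}$ and $d(H)\to b^2/2$. Apply Theorem 1(a). ∎
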